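\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\nb}{\overline{N}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Find}{\textsc{Find}}

\title{Approximating cliques in graphs of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that, on an $n$-vertex graph of VC-dimension at most $d$ and clique number $\omega$, runs in time $n^{O(d^2)}$ and finds a clique of size $\omega^{\Omega(1/d)}$. The same holds for independent sets. Such a guarantee was known for graphs excluding a half-graph, whereas for graphs excluding a co-matching only a logarithmic one was known~\cite{DMS26}. Under the Strongish Planted Clique Hypothesis, the exponent $\Omega(1/d)$ is optimal up to a factor $O(\log d)$.
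\end{abstract}

\section{Introduction}

On general graphs, the clique number $\omega(G)$ and the independence number $\alpha(G)$ resist approximation almost completely. It is NP-hard to approximate them within $n^{1-\eps}$, for every $\eps>0$~\cite{Zuc07}. Taking the optimum as a parameter does not help: under Gap-ETH, no algorithm with running time $f(\omega(G))\cdot n^{O(1)}$ is guaranteed to find a clique whose size tends to infinity with $\omega(G)$~\cite{CCK17}. One would like to know which restrictions on the input remove these barriers. Dvo\v{r}\'ak, Feldmann, Rai and Rz\k{a}\.zewski~\cite{DFRR20} raise this question for graphs with a forbidden induced subgraph. We study it for graphs of bounded VC-dimension.

\paragraph*{VC-dimension.}
A set $X$ of vertices is \emph{shattered} if each of its subsets has the form $N(v)\cap X$ for some vertex $v$. The \emph{VC-dimension} of a graph is the largest size of a shattered set. This is a mild restriction. It is bounded on every class that excludes a biclique as a subgraph, on every class of semi-algebraic graphs of bounded complexity, and on every hereditary class with $2^{o(n^2)}$ graphs on $n$ vertices; see~\cite{FPS19,NSS25} for background.

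For covering problems the benefit of this restriction is classical. For instance, a minimum dominating set can be approximated within a factor logarithmic in the optimum~\cite{BG95}. Much less is known for cliques and independent sets. Nguyen, Scott and Seymour~\cite{NSS25} proved that an $n$-vertex graph of bounded VC-dimension has a clique or an independent set of size $n^{\Omega(1)}$; see~\cite{SWZ26} for later work on the exponent. Constructive statements of this type give approximation ratios of the form $n^{1-\eps}$~\cite{BH92,BTTW20}. Such a ratio is vacuous as soon as the optimum is below $n^{1-\eps}$. Guarantees in terms of the optimum have been obtained for planar objects, using their geometry or topology~\cite{AM06,CPW23}.

\paragraph*{Excluded patterns.}
The work closest to ours is that of Dreier, M\"ahlmann and Siebertz~\cite{DMS26}. Distinct vertices $a_1,\dots,a_t,b_1,\dots,b_t$ form a \emph{half-graph} of order $t$ if $a_ib_j$ is an edge exactly when $i\le j$. They form a \emph{co-matching} of order $t$ if $a_ib_j$ is an edge exactly when $i\ne j$. Other adjacencies are arbitrary. The \emph{half-graph index} and the \emph{co-matching index} of a graph are the largest orders of these patterns in it.

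\begin{theorem}[\cite{DMS26}]\label{thm:dms}
Given an $n$-vertex graph $G$, one can find an independent set
\begin{enumerate}[nosep]
\item of size at least $\alpha(G)^{1/t}$ in time $O(n^{2t+2})$, if $G$ has half-graph index $t$;
\item of size at least $\log_{2t+2}\alpha(G)-2$ in time $O(n^3\log n)$, if $G$ has co-matching index $t$.
\end{enumerate}
\end{theorem}

Bounding either index bounds the VC-dimension, but not conversely. The authors of~\cite{DMS26} contrast their results with the case of bounded VC-dimension, where the success with dominating sets had no counterpart for independent sets. This leaves the following problem.

\begin{question}\label{q:main}
Is there, for every $d$, a polynomial-time algorithm that finds a clique of size $\omega(G)^{\Omega(1)}$, or an independent set of size $\alpha(G)^{\Omega(1)}$, in every graph $G$ of VC-dimension at most~$d$?
\end{question}

\paragraph*{Our results.}
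We answer Question~\ref{q:main} in the affirmative.

\begin{theorem}\label{thm:main}
There are an absolute constant $c$ and a deterministic algorithm that, given $d\ge1$ and an $n$-vertex graph $G$ of VC-dimension at most $d$, finds in time $n^{O(d^2)}$ a clique of size at least $\omega(G)^{1/(cd)}$ and an independent set of size at least $\alpha(G)^{1/(cd)}$.
\end{theorem}

In particular, both problems can be approximated within $n^{1-1/(cd)}$. The algorithm reads only the graph, so it applies to semi-algebraic graphs in any fixed dimension without a geometric representation. It also makes the logarithmic guarantee of Theorem~\ref{thm:dms} polynomial, at the price of a larger running time.

\begin{corollary}\label{cor:patterns}
Given an $n$-vertex graph $G$ whose co-matching index or half-graph index is at most $t\ge1$, one can find an independent set of size $\alpha(G)^{\Omega(1/t)}$ in time $n^{O(t^2)}$.
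\end{corollary}

The exponent in Theorem~\ref{thm:main} is close to the best possible, even for fixed-parameter algorithms. We show this under the Strongish Planted Clique Hypothesis (SPCH) of Manurangsi, Rubinstein and Schramm~\cite{MRS21}, which is recalled in Section~\ref{sec:hardness}.

\begin{theorem}\label{thm:hard}
Assume SPCH. There is a constant $c'$ such that for all sufficiently large $d$ and every computable function $f$, no algorithm with running time $f(\omega(G))\cdot n^{O(1)}$ finds a clique of size at least $\omega(G)^{c'\log d/d}$ in every graph $G$ of VC-dimension at most $d$.
\end{theorem}

The algorithms behind Theorem~\ref{thm:dms} recurse into a subgraph in which an index has decreased. We know of no such step for the VC-dimension, and our proof takes a different route. Its combinatorial core is a version of the Sauer--Shelah lemma for decision trees in which large batches of queries must be announced long in advance. We derive it from the counting argument of Pajor~\cite{Paj85}, in the ordered form due to Anstee, R\'onyai and Sali~\cite{ARS02}; see~\cite{Wal22} for a related treatment of decision trees. The other ingredients are $\eps$-nets~\cite{HW87}, iterative reweighting~\cite{Wel88,Cla95}, and chaining~\cite{Dud67}.

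\paragraph*{Structure of the paper.}
Section~\ref{sec:overview} is an informal account of the algorithm, and Section~\ref{sec:prelims} collects the tools. Section~\ref{sec:main-lemma} proves the lemma on decision trees, which Section~\ref{sec:proof} uses to prove Theorem~\ref{thm:main}. The proof of Theorem~\ref{thm:hard} in Section~\ref{sec:hardness} does not depend on these two sections. Section~\ref{sec:discussion} lists open questions.

\section{Overview of the proof}\label{sec:overview}

Suppose that $G$ contains a large clique $I$, unknown to the algorithm. To find a clique of size $2^h$, we recursively find a clique $Q$ of size $2^{h-1}$, and then a second one among the common neighbors of $Q$. The clique $Q$ need not be related to $I$, and its common neighborhood may miss $I$ entirely. We have to prevent this. Moreover, over all $T$ levels of the recursion we may lose only a factor $2^{O(dT)}$ in the size of $I$, and we may branch only polynomially often.

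\paragraph*{Protecting the hidden clique.}
Suppose that for any probability measure $\mu$ on the vertices we can find a clique $Q$ whose non-neighbors have total measure at most $1/16$. We then double the weights of these non-neighbors and repeat. After $O(\log q)$ rounds, at most a $1/q$ fraction of the vertices have been non-neighbors in a quarter of the rounds. So either one of the cliques is complete to a constant fraction of $I$, or a constant fraction of $I$ lies in a known set that is $q$ times smaller than the current one. We take $q\approx n^{1/T}$. Then the second outcome occurs at most $T$ times along a branch of the recursion, and we can afford $q^{O(d^2)}$ guesses per level.

\paragraph*{Finding one good vertex.}
The clique $I$ contains a net of $O(d)$ vertices, and every common neighbor of this net is adjacent to nearly all of $I$. If $\mu$ is concentrated on these common neighbors, then by double counting, half of the vertices of $I$ have a non-neighborhood of small measure. Guessing the net at every level would be too expensive. We therefore guess its neighborhoods only up to an error of measure $q^{-10}$. Either this is accurate enough, or much of $I$ hides in the error. In the latter case chaining again gives a much smaller set containing a good part of $I$.

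\paragraph*{From one vertex to a clique.}
We need the \emph{union} of the non-neighborhoods of the vertices of $Q$ to be small. For this, the subcliques built $\Delta$ levels further down should consist of vertices whose neighborhoods differ by at most about $4^{-\Delta}$ in measure. We enforce this by making them agree on a net for $\mu$ of size $d\cdot2^{O(\Delta)}$. So each level of the recursion hands down one net to every lower level. Each level also splits its vertex set according to the neighborhoods in all the nets it has received.

\paragraph*{The main lemma.}
It remains to count the classes produced by these splits. Applying the Sauer--Shelah lemma level by level gives $2^{O(dT^2)}$, which is too weak. One application to all nets at once is not possible, because they are chosen adaptively. However, a net of size $d\cdot 2^{O(\Delta)}$ is chosen $\Delta$ levels before it is used. The main lemma shows that this delay brings the count down to $2^{O(dT)}$. Each class is encoded by a set of marked queries, of which at most $d$ are pending at any time. A marked query that stays pending for $\Delta$ levels costs $O(\Delta)$ bits on average.

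\section{Preliminaries}\label{sec:prelims}

We write $[m]=\{1,\dots,m\}$, and $\log$ is the binary logarithm. All measures are probability measures with rational values.

\subsection{Graphs}
Graphs are finite and simple. Until the end of Section~\ref{sec:proof}, $G$ is a graph with vertex set $V$, with $n=|V|$ vertices, and of VC-dimension at most $d$, where $d\ge1$. For $v\in V$ and $Q\subseteq V$, let
\[
\nb(v)=V\setminus N(v)\qquad\text{and}\qquad \nb(Q)=\bigcup_{v\in Q}\nb(v).
\]
Thus $v\in\nb(v)$, and $V\setminus\nb(Q)$ is the set of common neighbors of $Q$.

For $Y\subseteq V$, two vertices $u,v$ are \emph{$Y$-equivalent} if $N(u)\cap Y=N(v)\cap Y$. We write $U/Y$ for the partition of a set $U\subseteq V$ into classes of this relation. The set $U$ is \emph{$Y$-uniform} if all its vertices are $Y$-equivalent.

\subsection{Shattering}
The Sauer--Shelah lemma~\cite{Sau72,She72} states that if $|Y|\le M$ and $M\ge d$, then
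\begin{equation}\label{eq:sauer}
|V/Y|\le\sum_{i=0}^{d}\binom{M}{i}\le (eM/d)^d .
\end{equation}

\begin{lemma}\label{lem:complement}
The complement of $G$ has VC-dimension at most $d+1$.
\end{lemma}
\begin{proof}
Suppose that a set $X$ of size $d+2$ is shattered in the complement. Then the vertices outside $X$ have at least $2^{d+2}-(d+2)$ different neighborhoods in $X$, in the complement and hence also in $G$. But~\eqref{eq:sauer} allows only $2^{d+2}-(d+2)-1$.
\end{proof}

A family $F\subseteq\{0,1\}^M$ \emph{shatters} $S\subseteq[M]$ if every vector in $\{0,1\}^S$ is the restriction of a member of $F$. For $\pi\in\{0,1\}^p$, let $F_\pi$ consist of the members of $F$ that begin with $\pi$. We call $S$ \emph{persistent} for $F$ if for every $p\in\{0,\dots,M\}$ there is $\pi\in\{0,1\}^p$ such that $F_\pi$ shatters $S\setminus[p]$. The next lemma is a weak form of the theorem on order-shattering from~\cite{ARS02}.

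\begin{lemma}\label{lem:persistent}
Every family $F\subseteq\{0,1\}^M$ has at least $|F|$ persistent sets.
\end{lemma}
\begin{proof}
We use induction on $M$, the case $M=0$ being trivial. For $b\in\{0,1\}$, regard $F_b$ as a family on the coordinates $2,\dots,M$, and let $\mathcal S_b$ be the collection of its persistent sets. Every member of $\mathcal S_0\cup\mathcal S_1$ is persistent for $F$. If $S\in\mathcal S_0\cap\mathcal S_1$, then $S\cup\{1\}$ is persistent for $F$ too. Indeed, the condition for $p\ge1$ is inherited from $F_0$, and the condition for $p=0$ holds because both $F_0$ and $F_1$ shatter $S$. This gives $|\mathcal S_0|+|\mathcal S_1|\ge|F|$ persistent sets.
\end{proof}

\subsection{Nets}
Let $\mu$ be a measure on $V$. An \emph{$\eps$-net} for $\mu$ is a subset of the support of $\mu$ that meets every set of measure greater than $\eps$ that has the form $\nb(u)$ or $N(u)\sd N(v)$. So if $Y$ is an $\eps$-net for $\mu$, then
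\begin{equation}\label{eq:net}
\mu\bigl(N(u)\sd N(v)\bigr)\le\eps\qquad\text{for all $Y$-equivalent $u$ and $v$.}
\end{equation}
The following is standard, see~\cite[Chapter~4]{Cha00}. We recall the halving argument because we need the size to be linear in $d$.

\begin{lemma}\label{lem:nets}
There is an absolute integer constant $c_0\ge1$ such that, given $\mu$ and $\eps\in(0,1/2]$, one can compute an $\eps$-net for $\mu$ of size at most $c_0d\eps^{-3}$, deterministically and in time polynomial in the input size and $1/\eps$.
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the family of the at most $n^2+n$ sets in the definition. By~\eqref{eq:sauer}, it has at most $2(eM/d)^{2d}$ traces on any $M\ge d$ points. By rounding, find a multiset $X$ on the support of $\mu$, whose size is a power of two between $2n/\eps$ and $4n/\eps$, in which the density of every set differs from its measure by at most $\eps/2$.

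While $M=|X|$ exceeds $c_0d\eps^{-3}$, split $X$ into pairs and keep a random element of each pair. Put $\eta_M=\sqrt{(2d\ln(eM/d)+2)/M}$. By Hoeffding's inequality, the density of a fixed set changes by more than $\eta_M$ with probability at most $2\exp(-\eta_M^2M)$. The sum of these probabilities over all traces of $\mathcal R$ is at most $4e^{-2}<1$. Hence the method of conditional probabilities finds a half in which no density changes by more than $\eta_M$. The errors $\eta_M$ add up to $O\bigl(\sqrt{\eps^3\ln(ec_0/\eps)/c_0}\bigr)$, which is at most $\eps/2$ if $c_0$ is large. So the final multiset meets every member of $\mathcal R$ of measure greater than $\eps$.
\end{proof}

\section{Main lemma}\label{sec:main-lemma}

Fix an integer $C\ge1$. The following definitions describe a decision tree in which a batch of $dC^\Delta$ adjacency queries may be asked, provided that it was announced $\Delta$ steps earlier.

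\begin{definition}
A \emph{schedule of height $h\ge0$} is a sequence $\bY=(Y_1,\dots,Y_h)$ of subsets of $V$. If $h\ge1$, then a \emph{successor} of $\bY$ is a schedule
\[
(Y_1\cup X_1,\dots,Y_{h-1}\cup X_{h-1}),\qquad\text{where } |X_j|\le dC^{h-j}\text{ for all } j\in[h-1].
\]
We write $\bY^-$ for the successor $(Y_1,\dots,Y_{h-1})$, and $\mathbf 0_h$ for the schedule of $h$ empty sets.
\end{definition}

\begin{definition}
For $U\subseteq V$ and a schedule $\bY$ of height $h$, define $L(U,\bY)$ as follows. If $U$ is empty, then $L(U,\bY)=0$. Otherwise $L(U,\bY)=1$ for $h=0$, and for $h\ge1$,
\[
L(U,\bY)=\sum_{U'\in U/Y_h}\ \max\{L(U',\bY') : \bY'\text{ is a successor of }\bY\}.
\]
\end{definition}

Three properties follow from the definition, the first one by induction on $h$.
\begin{enumerate}[label=(L\arabic*),nosep]
\item\label{L:mono} $L(U,\bY)$ is monotone in $U$, and it is at least $1$ if $U$ is nonempty.
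\item\label{L:add} If $h\ge1$, then $L(U,\bY)=\sum_{U'\in U/Y_h}L(U',\bY)$.
\item\label{L:succ} If $h\ge1$ and $U$ is $Y_h$-uniform, then $L(U',\bY')\le L(U,\bY)$ for every $U'\subseteq U$ and every successor $\bY'$ of $\bY$.
\end{enumerate}

\begin{lemma}\label{lem:main}
For every $T\ge1$ we have $L(V,\mathbf 0_T)\le(2eC)^{dT}$.
\end{lemma}

\begin{proof}
We first unfold the definition of $L$ into successively finer partitions $\Pp_T,\dots,\Pp_1$ of $V$. Each part $U\in\Pp_h$ carries a schedule $\bY$ of height $h$ such that $U$ is $Y_h$-uniform. Start with $\Pp_T=\{V\}$ and the schedule $\mathbf 0_T$. For $h\ge2$ and $U\in\Pp_h$, choose a successor $\bY'$ of the schedule of $U$ that maximizes $L(U,\bY')$. Let $X_1(U),\dots,X_{h-1}(U)$ be the sets that it adds. Put the classes of $U/Y'_{h-1}$ into $\Pp_{h-1}$, each with the schedule $\bY'$. This preserves the sum of the values of $L$, by~\ref{L:add}. Every part of $\Pp_1$ has value $1$, so
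\[
L(V,\mathbf 0_T)=|\Pp_1|.
\]

Let $U_h(v)$ be the part of $\Pp_h$ that contains $v$. By construction, for $j<T$ the part $U_j(v)$ consists of the vertices of $U_{j+1}(v)$ that have the same neighbors as $v$ in the set
\begin{equation}\label{eq:queries}
\bigcup_{h>j}X_j(U_h(v)).
\end{equation}

A \emph{slot} is a triple $\sigma=(h,j,p)$ with $1\le j<h\le T$ and $p\in[dC^{h-j}]$. Its \emph{length} is $\ell(\sigma)=h-j$, and it is \emph{pending} at the times $t$ with $j\le t<h$. Fix an order on $V$, and let $x_\sigma(v)$ be the $p$th vertex of $X_j(U_h(v))$, if there is one. Set $b_\sigma(v)=1$ if $x_\sigma(v)$ exists and is adjacent to $v$, and $b_\sigma(v)=0$ otherwise.

\begin{claim}\label{cl:code}
Let $t\in[T]$. Two vertices $u,v$ lie in the same part of $\Pp_t$ if and only if $b_\sigma(u)=b_\sigma(v)$ for all slots $\sigma=(h,j,p)$ with $j\ge t$.
\end{claim}
\begin{proof}
We use downward induction on $t$. For $t=T$ both conditions always hold. For $t<T$, each of them implies that $U_{t+1}(u)=U_{t+1}(v)$, so assume this. Then $x_\sigma(u)=x_\sigma(v)$ for all slots with $j=t$, and these vertices make up the set~\eqref{eq:queries} for $j=t$. Hence $u$ and $v$ agree on these slots exactly when $U_t(u)=U_t(v)$.
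\end{proof}

Order the slots by non-increasing $j$, and let $F$ be the family of the vectors $(b_\sigma(v))_\sigma$ for $v\in V$. By Claim~\ref{cl:code} we have $|F|=|\Pp_1|$.

\begin{claim}\label{cl:length}
If a set $S$ of slots is persistent for $F$, then $\sum_{\sigma\in S}\ell(\sigma)\le dT$.
\end{claim}
\begin{proof}
Fix $t\in[T-1]$, and let $S_t$ consist of the slots of $S$ that are pending at time $t$. The slots with $j>t$ form a prefix of the order, and this prefix is disjoint from $S_t$. So there is an assignment $\pi$ to the prefix such that $F_\pi$ shatters $S_t$. By Claim~\ref{cl:code}, the vectors of $F_\pi$ come from a single part $U\in\Pp_{t+1}$.

Every slot $\sigma=(h,j,p)$ of $S_t$ has $h\ge t+1$. Therefore $x_\sigma(v)$ does not depend on the choice of $v\in U$; call it $x_\sigma$. As $F_\pi$ shatters $S_t$, the vertices $x_\sigma$ for $\sigma\in S_t$ exist, are distinct, and form a shattered set in $G$. Thus $|S_t|\le d$. Finally, $\sum_{\sigma\in S}\ell(\sigma)=\sum_t|S_t|$.
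\end{proof}

There are at most $TdC^\Delta$ slots of length $\Delta$. By Lemma~\ref{lem:persistent} and Claim~\ref{cl:length},
\begin{align*}
|F|&\le\sum_{S}(2C)^{dT-\sum_{\sigma\in S}\ell(\sigma)}
=(2C)^{dT}\prod_\sigma\bigl(1+(2C)^{-\ell(\sigma)}\bigr)\\
&\le(2C)^{dT}\exp\Bigl(Td\sum_{\Delta\ge1}2^{-\Delta}\Bigr)=(2eC)^{dT},
\end{align*}
where $S$ ranges over all sets of slots.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

With $c_0$ as in Lemma~\ref{lem:nets}, put
\[
C=2^{18}c_0,\qquad m=2^{21}c_0d,\qquad K=8m,\qquad \eps_\Delta=4^{-\Delta}/16\quad(\Delta\ge1).
\]
Then Lemma~\ref{lem:nets} provides $\eps_\Delta$-nets of size at most $dC^\Delta$, and $\frac1{128}$-nets of size at most $m$. Fix an integer $T\ge1$. Let $q$ be the least power of two with $q\ge128m$ and $q^T\ge n$, and put $R=8\log q$.

\begin{definition}
Let $\bY$ be a schedule of height $h$. If $h=0$, then a \emph{$\bY$-clique} is a set of one vertex. If $h\ge1$, then a \emph{$\bY$-clique} is a $Y_h$-uniform clique that is the disjoint union of two $\bY^-$-cliques.
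\end{definition}

A $\bY$-clique has $2^h$ vertices. It remains a $\bY$-clique if the sets of $\bY$ are replaced by subsets.

\paragraph*{The procedure.}
The procedure $\Find(U,\bY)$ takes a set $U\subseteq V$ and a schedule $\bY$ of height $h\le T$. It either returns a set of vertices or fails. If $U$ is empty, it fails. If $U$ is nonempty and $h=0$, it returns one vertex of $U$. Otherwise it performs the steps below. Whenever a recursive call with the same schedule $\bY$ returns a set, the procedure stops and returns this set. If it reaches the end without returning, it fails.

\begin{enumerate}[label=\textbf{\arabic*.},ref=\arabic*,leftmargin=*]
\item\label{s:split} If $U$ is not $Y_h$-uniform, call $\Find(U',\bY)$ for every $U'\in U/Y_h$, and skip the remaining steps.

\item\label{s:chain} For each $i\in[T+1]$, compute a $q^{-9-i}$-net for the uniform measure on $U$. For $v\in V$, let $\rho_i(v)$ be the first vertex of $V$ that has the same neighbors in this net as $v$, and let $P_i=\rho_i(V)$. For all $i\in[T]$, $p\in P_i$ and $p'\in P_{i+1}$, consider the set $Z=U\cap(N(p)\sd N(p'))$. If $|Z|\le|U|/q^i$, call $\Find(Z,\bY)$.

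\item\label{s:weights} For each tuple $(p_1,\dots,p_m)\in P_1^m$, let $W=U\cap N(p_1)\cap\dots\cap N(p_m)$. If $|W|\le|U|/q$, call $\Find(W,\bY)$. Otherwise give weight $1$ to every vertex of $W$, and perform $R$ rounds of the following.
\begin{enumerate}[label=(\alph*),ref=\theenumi\alph*]
\item\label{s:first} Let $\mu$ be the measure on $W$ proportional to the weights. Compute an $\eps_{h-j}$-net $X_j$ for $\mu$, for each $j\in[h-1]$, and put
\[
U_\mu=\{u\in U:\mu(\nb(u))\le 1/32\},\qquad \bY_\mu=(Y_1\cup X_1,\dots,Y_{h-1}\cup X_{h-1}).
\]
Call $\Find(U_\mu,\bY_\mu)$. If this call fails, go on to the next tuple. Otherwise let $Q$ be its result.
\item\label{s:second} Call $\Find(U\setminus\nb(Q),\bY^-)$. If this call returns a set $Q'$, stop and return $Q\cup Q'$.
\item Double the weight of every vertex in $W\cap\nb(Q)$.
\end{enumerate}
After the last round, let $Z$ be the set of vertices whose weight was doubled at least $R/4$ times, and call $\Find(Z,\bY)$.
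\end{enumerate}

Note that $\bY_\mu$ and $\bY^-$ are successors of $\bY$. The analysis consists of three lemmas.

\begin{lemma}\label{lem:sound}
The call $\Find(U,\bY)$ terminates, and any set that it returns is a $\bY$-clique contained in $U$. Every set $Z$ formed at the end of Step~\ref{s:weights} satisfies $|Z|\le|U|/q$.
\end{lemma}

\begin{lemma}\label{lem:success}
If $U$ is nonempty and contains a clique of size at least $K^{1+h+\log_q|U|}\,L(U,\bY)$, then $\Find(U,\bY)$ does not fail.
\end{lemma}

Say that a call is \emph{proper} if its set $U$ is nonempty and it does not branch in Step~\ref{s:split}. Put $B=q^{100dm}$.

\begin{lemma}\label{lem:time}
If $U$ is nonempty, then the recursion tree of $\Find(U,\bY)$ contains at most $(4B)^{h+\log_q|U|}\,L(U,\bY)$ proper calls.
\end{lemma}

We first deduce the theorem and its corollary.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:complement} it suffices to find a clique. Since $K$ and $m$ are linear in $d$, there is an absolute constant $c_1$ such that $256m\le2^{c_1d}$ and
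\[
K^{2T+1}(2eC)^{dT}\le2^{c_1dT}\qquad\text{for all }d,T\ge1 .
\]
The algorithm runs $\Find(V,\mathbf 0_T)$ for every $T\ge1$ with $2^{c_1dT}\le n$, and outputs the largest set returned. If all these calls fail, it outputs an edge, or a vertex if $G$ has no edges. By Lemma~\ref{lem:sound} the output is a clique.

Let $\omega=\omega(G)$ and $T=\lfloor\log\omega/(c_1d)\rfloor$. If $T=0$, then $\omega^{1/(c_1d)}<2$ and the output is large enough. Suppose that $T\ge1$. We have $\log_qn\le T$, so Lemmas~\ref{lem:main} and~\ref{lem:success} show that $\Find(V,\mathbf 0_T)$ does not fail. It returns a clique of size
\[
2^T\ge2^{(T+1)/2}\ge\omega^{1/(2c_1d)}.
\]

It remains to bound the running time. For each value of $T$ that is used, we have $q\le2^{c_1d}n^{1/T}$, hence $q^T\le n^2$. Also $L(V,\mathbf 0_T)\le n$. By Lemma~\ref{lem:time}, the number of proper calls is at most $(4B)^{2T}n=n^{O(d^2)}$. All nets have precision at least $n^{-O(1)}$, and all weights are integers not exceeding $q^8$. So a single call takes time $n^{O(d^2)}$, not counting the recursion. Every call that is not proper is the root or a child of a proper call. The total time is therefore $n^{O(d^2)}$.
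\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:patterns}]
It suffices to show that the VC-dimension is at most $2t+1$. Suppose that a set of size $2t+2$ is shattered, and let $A$ consist of $t+1$ of its vertices. Every subset of $A$ equals $N(v)\cap A$ for at least $2^{t+1}>|A|$ vertices $v$, one of which lies outside $A$. This yields both a co-matching and a half-graph of order $t+1$.
\end{proof}

We now prove the three lemmas, each by induction on the pair $(h,|U|)$ in the lexicographic order. The first one rests on the following observation.

\begin{claim}\label{cl:tight}
Let $h\ge1$, and let $X_j$ be an $\eps_{h-j}$-net for a measure $\mu$, for each $j\in[h-1]$. If $Q$ is an $(X_1,\dots,X_{h-1})$-clique and $v\in Q$, then $\mu(\nb(Q))\le\mu(\nb(v))+1/32$.
\end{claim}
\begin{proof}
The definition splits $Q$ along a complete binary tree. For $j\in[h-1]$ this tree has $2^{h-1-j}$ nodes at height $j$, and each of them is an $X_j$-uniform set. For every such node, choose a pair $uu'$ with one vertex in each of its two children. By~\eqref{eq:net}, we have $\mu(N(u)\sd N(u'))\le\eps_{h-j}$.

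The chosen pairs form a spanning tree on $Q$. A vertex of $\nb(Q)\setminus\nb(v)$ is adjacent to some but not all vertices of $Q$, so it lies in $N(u)\sd N(u')$ for one of these pairs. Hence
\[
\mu\bigl(\nb(Q)\setminus\nb(v)\bigr)\le\sum_{\Delta\ge1}2^{\Delta-1}\eps_\Delta=\frac1{32}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
By induction, the set $Q$ obtained in Step~\ref{s:first} is a $\bY_\mu$-clique contained in $U_\mu$. Claim~\ref{cl:tight} gives $\mu(\nb(Q))\le1/16$. Thus each round multiplies the total weight by at most $17/16\le2^{1/8}$. At the end, every vertex of $Z$ has weight at least $2^{R/4}$, so
\[
|Z|\le|W|\cdot2^{R/8}\cdot2^{-R/4}\le|U|/q .
\]
Consequently every recursive call decreases $(h,|U|)$, and the procedure terminates.

A set returned by a recursive call with schedule $\bY$ is as required, by induction. Consider a set $Q\cup Q'$ returned in Step~\ref{s:second}. Both $Q$ and $Q'$ are $\bY^-$-cliques. They are disjoint and complete to each other, since $Q'$ avoids $\nb(Q)$. Their union lies in $U$, which is $Y_h$-uniform, so it is a $\bY$-clique.
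\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:success}]
Let $I\subseteq U$ be a clique as in the statement, and let $k=|I|$. The case $h=0$ is trivial. If $U$ is not $Y_h$-uniform, then by~\ref{L:add} some class $U'\in U/Y_h$ satisfies
\[
|I\cap U'|\ge K^{1+h+\log_q|U|}\,L(U',\bY),
\]
and we apply induction to $U'$.

So assume that $h\ge1$ and that $U$ is $Y_h$-uniform, and suppose for contradiction that the call fails. Note that $k\ge K$. By induction, together with~\ref{L:mono} and~\ref{L:succ}, the following two statements hold.
\begin{enumerate}[label=(\roman*)]
\item\label{i:zoom} If the procedure calls $\Find(U',\bY)$ and $|U'|\le|U|/q^i$ for some $i\ge1$, then $|I\cap U'|<k/K^i$. Otherwise this call would return a set, and so would the procedure.
\item\label{i:down} If $U'\subseteq U$ contains at least $k/4$ vertices of $I$ and $\bY'$ is a successor of $\bY$, then $\Find(U',\bY')$ does not fail.
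\end{enumerate}

\begin{claim}\label{cl:chain}
For every vertex $a$, the set $N(a)\sd N(\rho_1(a))$ contains at most $k/(4m)$ vertices of $I$.
\end{claim}
\begin{proof}
By~\eqref{eq:net}, for every $i\in[T+1]$ we have
\begin{equation}\label{eq:rep}
\bigl|U\cap\bigl(N(a)\sd N(\rho_i(a))\bigr)\bigr|\le|U|/q^{9+i}.
\end{equation}
For $i=T+1$ the right-hand side is less than $1$. Therefore $U\cap(N(a)\sd N(\rho_1(a)))$ is covered by the sets
\[
Z_i=U\cap\bigl(N(\rho_i(a))\sd N(\rho_{i+1}(a))\bigr),\qquad i\in[T].
\]
By~\eqref{eq:rep} we have $|Z_i|\le|U|/q^i$, so Step~\ref{s:chain} calls $\Find(Z_i,\bY)$. By~\ref{i:zoom}, these sets together contain at most $\sum_{i\ge1}k/K^i\le k/(4m)$ vertices of $I$.
\end{proof}

Choose $a_1,\dots,a_m\in I$, not necessarily distinct, that include a $\frac1{128}$-net for the uniform measure on $I$. Then
\begin{equation}\label{eq:tests}
|I\cap\nb(x)|\le k/128\qquad\text{for every common neighbor $x$ of }a_1,\dots,a_m.
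\end{equation}
Consider the execution of Step~\ref{s:weights} for the tuple with $p_i=\rho_1(a_i)$. The vertex $a_i$ is adjacent to all other vertices of $I$. By Claim~\ref{cl:chain}, the vertex $p_i$ has at most $1+k/(4m)\le k/(2m)$ non-neighbors in $I$. Hence
\[
|I\cap W|\ge k/2 .
\]
By~\ref{i:zoom} we must have $|W|>|U|/q$, so the procedure starts the rounds.

\begin{claim}\label{cl:half}
In every round, $U_\mu$ contains at least half of $I$.
\end{claim}
\begin{proof}
Let $D$ be the set of vertices of $W$ that are not common neighbors of $a_1,\dots,a_m$. Each of them lies in $N(a_i)\sd N(p_i)$ for some $i$. So~\eqref{eq:rep} gives $|D|\le m|U|/q^{10}\le m|W|/q^9$. All weights lie between $1$ and $2^R=q^8$, hence $\mu(D)\le m/q\le1/128$. Using~\eqref{eq:tests} for the vertices of $W\setminus D$, we get
\[
\frac1k\sum_{a\in I}\mu(\nb(a))=\sum_{x\in W}\mu(x)\,\frac{|I\cap\nb(x)|}{k}\le\frac1{128}+\mu(D)\le\frac1{64}.
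\]
The claim follows from Markov's inequality.
\end{proof}

By Claim~\ref{cl:half} and~\ref{i:down}, the call in Step~\ref{s:first} returns a set $Q$ in every round. The call in Step~\ref{s:second} must then fail, so by~\ref{i:down} we have $|I\setminus\nb(Q)|<k/4$. Thus all $R$ rounds take place, and each of them doubles the weights of at least half of the vertices of $I\cap W$.

It follows that at least a third of the vertices of $I\cap W$ have their weight doubled at least $R/4$ times. The final set $Z$ therefore satisfies $|I\cap Z|\ge k/6\ge k/K$. Since $|Z|\le|U|/q$ by Lemma~\ref{lem:sound}, this contradicts~\ref{i:zoom}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
The case $h=0$ is trivial. If $U$ is not $Y_h$-uniform, the bound follows from induction and~\ref{L:add}. So assume that $h\ge1$ and that $U$ is $Y_h$-uniform. By~\eqref{eq:sauer} and Lemma~\ref{lem:nets},
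\[
|P_i|\le\bigl(ec_0q^{3(9+i)}\bigr)^d\le q^{31di}.
\]
Assign \emph{order} $i$ to the calls made in Step~\ref{s:chain} for the index $i$, and order $1$ to the calls with schedule $\bY$ made in Step~\ref{s:weights}. There are at most $B^i$ calls of order $i$, and each has a set of size at most $|U|/q^i$. The remaining calls use a successor of $\bY$, and there are at most $2R|P_1|^m\le B$ of them.

Let $\Lambda=(4B)^{h+\log_q|U|}L(U,\bY)$, so that $\Lambda\ge4$. Calls with an empty set contribute nothing. By induction, \ref{L:mono} and~\ref{L:succ}, the number of proper calls is at most
\[
1+B\cdot\frac{\Lambda}{4B}+\sum_{i\ge1}B^i\cdot\frac{\Lambda}{(4B)^i}\le\Bigl(\frac14+\frac14+\frac13\Bigr)\Lambda\le\Lambda.\qedhere
\]
\end{proof}

\section{Hardness of approximation}\label{sec:hardness}

In this section we prove Theorem~\ref{thm:hard}. SPCH~\cite{MRS21} asserts the existence of $\delta\in(0,1/2)$ with the following property. No algorithm running in time $n^{o(\log n)}$ accepts $G(n,1/2)$ with a planted clique of size $\lceil n^\delta\rceil$ with probability at least $2/3$, while accepting $G(n,1/2)$ itself with probability at most $1/3$. Algorithms may be randomized. We use the following properties of the randomized graph product.

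\begin{theorem}[{\cite[Section~2]{MRS21}}]\label{thm:mrs}
Let $\delta\in(0,1)$, let $\ell\ge k\ge20$ satisfy $k\ell\le n^{0.99\delta}$, and let $M=\lceil10kn^{(1-\delta)\ell}\rceil$. From an $n$-vertex graph $G_0$ one can construct, in randomized time polynomial in $M$ and $n$, a graph $H$ on at most $M$ vertices with the following properties.
\begin{enumerate}[nosep]
\item If $G_0$ has a clique of size $\lceil n^\delta\rceil$, then with probability at least $0.9$ the graph $H$ has a clique of size $k$.
\item If $G_0$ is drawn from $G(n,1/2)$, then with probability at least $0.9$ every set $S$ of at most $k$ vertices of $H$ spans at most $\gamma|S|$ edges, where $\gamma=10^7\log n/(\ell\delta^2)$.
\end{enumerate}
\end{theorem}

We combine this with a consistency graph in the style of Feige, Goldwasser, Lov\'asz, Safra and Szegedy~\cite{FGL96}. Let $H$ be a graph and let $r,s\ge2$. A vertex of the graph $H_{r,s}$ is a set
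\[
\{((1,i_1),v_1),\dots,((r,i_r),v_r)\},
\]
where $i_1,\dots,i_r\in[s]$ and $v_1,\dots,v_r$ are distinct, pairwise adjacent vertices of $H$. We regard it as a partial injection from $[r]\times[s]$ to $V(H)$. Two distinct vertices of $H_{r,s}$ are adjacent if their union is again a partial injection.

\begin{lemma}\label{lem:reduction}
The graph $H_{r,s}$ has VC-dimension $O(r\log r)$ and clique number at most $s^r$. Moreover:
\begin{enumerate}[nosep]
\item if $H$ has a clique of size $rs$, then $\omega(H_{r,s})=s^r$;
\item if every set $S$ of at most $rs$ vertices of $H$ spans at most $\gamma|S|$ edges, then $\omega(H_{r,s})\le rs(2\gamma)^{r-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be a set of $x$ vertices of $H_{r,s}$. The neighborhood of a vertex in $X$ is determined by the following data, for each $j\in[r]$: which of the at most $x$ indices used by $X$ in position $j$ equals $i_j$, if any, and which of the at most $rx$ vertices of $H$ used by $X$ equals $v_j$, if any. So if $X$ is shattered, then $2^x\le((x+1)(rx+1))^r$. This gives $x=O(r\log r)$.

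Adjacent vertices have different tuples $(i_1,\dots,i_r)$, so $\omega(H_{r,s})\le s^r$. A bijection from $[r]\times[s]$ to a clique of $H$ yields a clique of exactly this size.

Finally, the union of a clique of $H_{r,s}$ is a partial injection. Its image $S$ has at most $rs$ vertices, and distinct members of the clique give distinct $r$-vertex cliques in $H[S]$. Under the assumption of the second item, $H[S]$ is $2\gamma$-degenerate, so it has at most $rs(2\gamma)^{r-1}$ such cliques.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For large $d$, Lemma~\ref{lem:reduction} lets us fix $r\ge2$ with $r=\Omega(d/\log d)$ such that all graphs $H_{r,s}$ have VC-dimension at most $d$. It suffices to rule out an algorithm that finds a clique of size $\omega(G)^{2/r}$ in time $f(\omega(G))\cdot|V(G)|^{O(1)}$. Suppose that one exists; we may assume that $f$ is non-decreasing.

Let $G_0$ be an $n$-vertex instance of the planted clique problem. Let $s=s(n)$ tend to infinity so slowly that $f(s^r)\le n$ and $rs\le\sqrt{\log n}$. Apply Theorem~\ref{thm:mrs} with $k=rs$ and $\ell=\lceil\log n/\log k\rceil$, which is possible for large $n$. Then $M=n^{o(\log n)}$ and $\gamma=O(\log s)$. Run the algorithm on $H_{r,s}$, and accept if it returns a clique of size at least $s^2$. The whole computation takes time $n^{o(\log n)}$.

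If $G_0$ has a planted clique, then with probability at least $0.9$ we have $\omega(H_{r,s})=s^r$, and we accept. If $G_0$ is drawn from $G(n,1/2)$, then with probability at least $0.9$ we have $\omega(H_{r,s})\le rs(2\gamma)^{r-1}$. This is less than $s^2$ for large $n$, so we reject. This contradicts SPCH.
\end{proof}

\section{Discussion}\label{sec:discussion}

Under SPCH, Theorems~\ref{thm:main} and~\ref{thm:hard} place the best exponent achievable in polynomial time between $\Omega(1/d)$ and $O(\log d/d)$. The logarithm comes only from the bound on the VC-dimension in Lemma~\ref{lem:reduction}. A reduction with the same gap and VC-dimension $O(r)$ would remove it.

\begin{question}
Is the best exponent achievable in polynomial time of order $1/d$? Can hardness be based on a worst-case assumption, such as Gap-ETH?
\end{question}

We made no attempt to optimize the constants, which are very large. The degree of our running time depends on $d$ because Step~\ref{s:weights} guesses $O(d)$ approximate neighborhoods, each from a list of size $q^{O(d)}$. Both this degree and the degree in the first part of Theorem~\ref{thm:dms} grow with the complexity of the class.

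\begin{question}
Can a clique of size $\omega(G)^{\eps(d)}$, for some $\eps(d)>0$, be found in time $f(d)\cdot n^{O(1)}$, or at least in time $f(d,\omega(G))\cdot n^{O(1)}$?
\end{question}

\end{document}
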